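\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}

\newcommand{\up}{\upharpoonright}
\newcommand{\ra}{\rightarrow}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\MA}{\mathrm{MA}_{\omega_1}}
\newcommand{\PR}{\mathrm{Pr}_0(\omega_1,\omega_1,\omega)}

\begin{document}

\title{Towers yield strong colorings and $\mathscr{K}_2$ implies MA$_{\omega_1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\mathfrak{t}=\omega_1$ implies $\mathrm{Pr}_0(\omega_1,\omega_1,\omega)$. Hence every Suslin tree, over every ground model, forces the failure of $\mathcal{K}_2$. Peng and Wu had obtained this failure in a particular model of MA$_{\omega_1}(S)[S]$. The same construction shows that MA$_{\omega_1}$ holds if every c.c.c.\ poset has property (K), which settles a problem of Todorcevic and Velickovic.
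\end{abstract}

\maketitle

\section{Introduction}

Todorcevic and Velickovic \cite{tv} showed that Martin's axiom is a Ramsey-theoretic statement: $\MA$ holds iff every uncountable c.c.c.\ poset has an uncountable centered subset. Here a set is \emph{centered} if each of its finite subsets has a lower bound. It is then natural to ask how much of this strength is already present in dimension two.

A poset has \emph{property (K)} (respectively, \emph{precaliber $\omega_1$}) if each uncountable subset contains an uncountable pairwise compatible (respectively, centered) set. The two standard two-dimensional fragments of $\MA$ are the following.
\begin{itemize}
\item (\cite{tv}) $\ms{K}_2$: all c.c.c.\ posets have property (K).
\item (\cite{lt}) $\mc{K}_2$: if $c:[\omega_1]^2\ra 2$ and the finite $0$-homogeneous sets form a c.c.c.\ poset under reverse inclusion, then $c$ has an uncountable $0$-homogeneous set.
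\end{itemize}
Both are refuted by a sufficiently strong coloring. Write $a(i)$ for the $i$th smallest element of a set $a$ of ordinals.
\begin{itemize}
\item $\mathrm{Pr}_0(\omega_1,\kappa,\theta)$, for $\theta\leq\omega$: some $c:[\omega_1]^2\ra\kappa$ has the property that for all $n<\theta$, all pairwise disjoint $a_\alpha\in[\omega_1]^n$ $(\alpha<\omega_1)$ and all $h:n\times n\ra\kappa$, one can find $\alpha<\beta$ with $c(a_\alpha(i),a_\beta(j))=h(i,j)$ for all $i,j<n$.
\item $\mathrm{Pr}_1(\omega_1,\kappa,\theta)$: the same, for constant $h$ only.
\end{itemize}
One has $\MA\Rightarrow\ms{K}_2\Rightarrow\mc{K}_2\Rightarrow\neg\mathrm{Pr}_1(\omega_1,2,\omega)$. For finite $\theta$ such colorings exist in ZFC, by work of Peng and Wu \cite{pw18} that builds on \cite{st87} and \cite{moore}. For $\theta=\omega$, Todorcevic \cite{st89} obtained $\mathrm{Pr}_0(\omega_1,\omega,\omega)$ from $\mathfrak{b}=\omega_1$. Two questions have remained from that period.

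\begin{question}[implicit in {\cite[1.5]{st89}}]\label{q1}
Can $\mathfrak{b}=\omega_1$ be weakened to $\mathfrak{t}=\omega_1$ in Todorcevic's theorem?
\end{question}

\begin{question}[\cite{tv}]\label{q2}
Is $\ms{K}_2$ equivalent to $\MA$?
\end{question}

A Suslin tree $S$ forces $\mathfrak{t}=\omega_1$. So natural candidates for negative answers were the models of $\MA(S)[S]$ and $\mathrm{PFA}(S)[S]$. These are the extensions by $S$ of models of the forcing axiom for c.c.c., respectively proper, posets that keep $S$ Suslin. Larson and Todorcevic \cite{lt} asked whether $\mc{K}_2$ follows from $\MA(S)[S]$. Peng and Wu \cite{pw} showed that it does not, by building a model of $\MA(S)[S]+\PR$ with a specially designed iteration. Peng \cite{pengch} later obtained $\mathrm{Pr}_1(\omega_1,2,\omega)$ in the models of $\MA(S)[S]$ that are c.c.c.\ extensions of a model with a thin Kurepa family. Both papers use a coherent tree, and both leave the case of $\mathrm{PFA}(S)[S]$ open.

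We show that nothing has to be assumed about the tree or the ground model, because Question \ref{q1} has a positive answer.

\begin{thm}\label{thm1}
$\mathfrak{t}=\omega_1$ implies $\PR$. In particular, every Suslin tree forces $\PR$, and $\mc{K}_2$ fails in every model of $\MA(S)[S]$ or $\mathrm{PFA}(S)[S]$.
\end{thm}

It follows that there is an S-space whenever $\mathfrak{t}=\omega_1$, for example whenever $2^\omega<2^{\omega_1}$. Under the P-ideal dichotomy the hypothesis of Theorem \ref{thm1} is also necessary (Corollary \ref{pid}).

The best previous result on Question \ref{q2} is Peng's theorem \cite[Theorem 1]{pengfr} that the three-dimensional statement $\ms{K}_3$ implies $\MA$. A negative answer in dimension two was conjectured in \cite{tv}. Our coloring gives a positive one.

\begin{thm}\label{thm2}
If the product of any two c.c.c.\ posets is c.c.c., then every poset with property (K) has precaliber $\omega_1$. Consequently, $\ms{K}_2$ is equivalent to $\MA$.
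\end{thm}

Here $\ms{K}_2$ cannot be replaced by $\mc{K}_2$, which is strictly weaker than $\MA$ by \cite[Theorem 6]{pengfr}. Our argument does not decide the following.

\begin{question}
Does productivity of the c.c.c.\ alone imply $\MA$?
\end{question}

Section 2 fixes notation for walks on ordinals. In Section 3 we attach a coloring to any \emph{sparse} family of subsets of $\omega$ and prove, in ZFC, that it realizes all patterns on \emph{admissible} sets. Section 4 applies this to a tower, and Section 5 to a poset without precaliber $\omega_1$.

\section{Preliminary}

A \emph{tower} is a $\subseteq^*$-decreasing sequence of infinite subsets of $\omega$ such that no infinite set is almost contained in all of them, and $\mathfrak{t}$ is the least length of a tower. By \cite{roth}, $\mathfrak{t}=\omega_1$ iff $\mathfrak{p}=\omega_1$. As usual, every node of a Suslin tree is assumed to have uncountably many successors.

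We use Todorcevic's walks (\cite{st87}, \cite{st07}). Let $C_{\beta+1}=\{\beta\}$, and for limit $\beta<\omega_1$ let $C_\beta$ be a cofinal subset of $\beta$ of order type $\omega$. Limit ordinals are nonzero. For $\xi\leq\beta$, the \emph{walk from $\beta$ to $\xi$} is the sequence $\beta=\beta_0>\dots>\beta_p=\xi$ given by $\beta_{k+1}=\min(C_{\beta_k}\setminus\xi)$. Its set of terms is $\Tr(\xi,\beta)$. For a limit ordinal $\delta<\beta$, put
$$\lambda(\delta,\beta)=\sup\{\eta+1:\eta\in C_\tau\cap\delta\text{ for some }\tau\in\Tr(\delta,\beta)\setminus\{\delta\}\}.$$
The supremum is over a finite set, so $\lambda(\delta,\beta)<\delta$. The next fact is immediate from the definition.

\begin{fact}\label{walk}
If $\lambda(\delta,\beta)\leq\xi<\delta$, then the walk from $\beta$ to $\xi$ is the walk from $\beta$ to $\delta$ followed by the walk from $\delta$ to $\xi$.
\end{fact}

Fix one-to-one functions $e_\beta:\beta\ra\omega$ $(\beta<\omega_1)$ such that
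$$D(\alpha,\beta)=\{\xi<\alpha:e_\alpha(\xi)\neq e_\beta(\xi)\}$$
is finite for all $\alpha<\beta$ (see \cite[Section 3.2]{st07}). For uncountable $\Gamma\subseteq\omega_1$, let
$$U_\Gamma=\{t\in\omega^{<\omega_1}:t\subseteq e_\varepsilon\text{ for uncountably many }\varepsilon\in\Gamma\}.$$
This is a tree under inclusion. We write $ht(t)$ for the domain of $t$.

\begin{fact}\label{tree}
Let $\Gamma\subseteq\omega_1$ be uncountable.
\begin{enumerate}[(a)]
\item The levels of $U_\Gamma$ are countable, and every $t\in U_\Gamma$ has two distinct extensions in $U_\Gamma$ of the same height.
\item Let $M\prec H(\omega_2)$ be countable with $e,\Gamma\in M$, and let $\gamma=M\cap\omega_1$. Then $U_\Gamma\cap M=\{t\in U_\Gamma:ht(t)<\gamma\}$. Moreover, $e_\varepsilon\up\xi\in U_\Gamma$ whenever $\varepsilon\in\Gamma\setminus\gamma$ and $\xi<\gamma$.
\end{enumerate}
\end{fact}
\begin{proof}
The set $\{e_\varepsilon\up\xi:\varepsilon\geq\xi\}$ consists of finite modifications of $e_\xi$. So it is countable, and it is a subset of $M$ if $\xi\in M$. By countability, $t\in U_\Gamma$ has an extension on every higher level of $U_\Gamma$. If these extensions were unique, their union would map $\omega_1$ injectively into $\omega$. For the last assertion, the set $\{\varepsilon'\in\Gamma:e_\varepsilon\up\xi\subseteq e_{\varepsilon'}\}$ belongs to $M$ and has the element $\varepsilon\notin M$, so it is uncountable.
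\end{proof}

We also need a theorem of Parovi\v{c}enko.

\begin{fact}[\cite{par}]\label{par}
Every Boolean algebra of size at most $\omega_1$ embeds into $P(\omega)/\mathrm{fin}$.
\end{fact}

\section{A coloring from a sparse family}

\begin{defn}
Let $\mathbf{A}=\langle A_{\gamma,l}:\gamma<\omega_1,\ l<\omega\rangle$ be a family of subsets of $\omega$.
\begin{enumerate}
\item $\mathbf{A}$ is \emph{sparse} if for every $n<\omega$ and every sequence $\langle u_k:k<\omega\rangle$ with $u_k\in[\omega\setminus k]^{\leq n}$, there are only countably many pairs $(\gamma,l)$ such that $A_{\gamma,l}$ meets every $u_k$.
\item A finite set $a\subseteq\omega_1$ is \emph{$\mathbf{A}$-admissible} if any finitely many of the sets
$$A_{\tau,e_\beta(\tau)}\qquad(\beta\in a,\ \tau<\beta)$$
have infinite intersection.
\end{enumerate}
\end{defn}

Subsets of admissible sets are admissible. The aim of this section is the following theorem of ZFC.

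\begin{thm}\label{main}
Let $\mathbf{A}$ be sparse. Then there is $c:[\omega_1]^2\ra\omega_1$ with the following property. For every $0<n<\omega$, every uncountable family $\ms{A}\subseteq[\omega_1]^n$ of pairwise disjoint $\mathbf{A}$-admissible sets and every $h:n\times n\ra\omega_1$, there are $a,b\in\ms{A}$ such that $\max a<\min b$ and
$$c(a(i),b(j))=h(i,j)\text{ for all }i,j<n.$$
\end{thm}

The proof has three steps.
\begin{enumerate}[($\bigstar$1)]
\item We assign to each pair $\alpha<\beta$ a finite set $W(\alpha,\beta)$. We show that one ordinal $\gamma$, taken from a prescribed stationary set, can be inserted into all the sets $W(a(i),b(j))$ at once.
\item We select an ordinal by reading $W(\alpha,\beta)$ from the bottom up, remembering only one candidate at a time.
\item We show that $\gamma$ can be made the selected ordinal. Sparseness allows $\gamma$ to displace the candidates that come from below, and admissibility allows it to survive to the top.
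\end{enumerate}

For $\xi<\alpha<\beta$, let
$$\ex(\xi,\alpha,\beta)=\min(\Tr(\xi,\beta)\setminus\alpha)$$
be the last term of the walk from $\beta$ to $\xi$ that is at least $\alpha$. Ordinals of this form underlie the square-bracket operation (\cite{st87}, \cite{st07}). Put
$$W(\alpha,\beta)=\{\ex(\xi,\alpha,\beta):\xi\in D(\alpha,\beta)\}\setminus\{\beta\}.$$
This is a finite subset of $[\alpha,\beta)$.

\begin{defn}
A sequence $\langle a_\varepsilon:\varepsilon\in\Gamma\rangle$ of nonempty finite subsets of $\omega_1$ is \emph{based at $\mu$} if $\Gamma$ is an uncountable set of countable limit ordinals and, for all $\varepsilon\in\Gamma$ and $\beta\in a_\varepsilon$,
$$\varepsilon<\beta,\qquad\mu\in C_\varepsilon,\qquad\lambda(\varepsilon,\beta)\leq\mu,\qquad D(\varepsilon,\beta)\subseteq\mu.$$
\end{defn}

The next lemma is step ($\bigstar$1). The idea of making two coherent functions agree or disagree on chosen parts of a walk is due to Moore \cite[Section 4]{moore}.

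\begin{lem}\label{insert}
Let $\langle a_\varepsilon:\varepsilon\in\Gamma\rangle$ be based at $\mu$, let $t\in U_\Gamma$ and let $\Sigma\subseteq\omega_1$ be stationary. Then there are $\rho<\omega_1$ and a stationary $\Sigma'\subseteq\Sigma$ such that the following holds.

Whenever $\rho<\delta<\gamma$ with $\delta$ a limit ordinal and $\gamma\in\Sigma'$, there are $\varepsilon\in\Gamma$ above $\gamma$ and $t'\in U_\Gamma$ with $t\subseteq t'$ and $ht(t')<\delta$ which have this property: if $\zeta\in\Gamma$, $t'\subseteq e_\zeta$, $\alpha\in a_\zeta\cap\delta$ and $\beta\in a_\varepsilon$, then
\begin{enumerate}[(i)]
\item $W(\alpha,\beta)\cap\delta=W(\alpha,\delta)$, and $e_\beta$ agrees with $e_\delta$ on $[\alpha,\delta)$;
\item $\gamma\in W(\alpha,\beta)$ and $e_\beta(\gamma)=e_\varepsilon(\gamma)$;
\item $W(\alpha,\beta)\setminus\delta\subseteq\{\delta,\gamma\}\cup(\Tr(\varepsilon,\beta)\setminus\{\beta\})$.
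\end{enumerate}
\end{lem}
\begin{proof}
Stationarily many $\gamma\in\Sigma$ have the form $M\cap\omega_1$ for a countable $M\prec H(\omega_2)$ containing $e,\Gamma,\mu,t$. Consider such $\gamma$ and $M$.

Choose $\varepsilon\in\Gamma$ above $\gamma$ with $t\subseteq e_\varepsilon$. Choose $\rho_0<\gamma$ above $\mu$, $ht(t)$ and $\lambda(\gamma,\varepsilon)$. By Fact \ref{tree} and elementarity, $e_\varepsilon\up\rho_0$ has two distinct extensions of the same height in $U_\Gamma\cap M$. One of them, say $s$, is not an initial segment of $e_\varepsilon$. Choose $\varepsilon'\in\Gamma$ above $\gamma$ with $s\subseteq e_{\varepsilon'}$. Then
$$E=\{\xi<\gamma:e_\varepsilon(\xi)\neq e_{\varepsilon'}(\xi)\}$$
is a nonempty finite subset of $[\rho_0,\gamma)$. Choose $\rho\in C_\gamma$ above $\max E$. By the pressing down lemma, the same $\rho$ is chosen for all $\gamma$ in a stationary set $\Sigma'\subseteq\Sigma$.\medskip

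Now let $\rho<\delta<\gamma$ with $\delta$ a limit and $\gamma\in\Sigma'$. Let $\varepsilon,\varepsilon',\rho_0,E$ be the objects chosen for $\gamma$. Pick $\theta\in C_\delta$ such that
$$\rho\leq\theta,\qquad\lambda(\delta,\gamma)\leq\theta,\qquad D(\delta,\varepsilon)\subseteq\theta,$$
and put $t'=e_{\varepsilon'}\up(\theta+1)$. Then $t\subseteq t'$ and $ht(t')<\delta$, and $t'\in U_\Gamma$ by Fact \ref{tree}(b).

Let $\zeta,\alpha,\beta$ be as in the statement. The ordinals are arranged as follows:
$$\mu<\rho_0<\rho\leq\theta<\zeta<\alpha<\delta<\gamma<\varepsilon<\beta.$$
On $[\mu,\theta)$ we have $e_\alpha=e_\zeta=e_{\varepsilon'}$. On $[\mu,\varepsilon)$ we have $e_\beta=e_\varepsilon$, and hence on $[\theta,\delta)$ we have $e_\beta=e_\delta$. This gives the assertions about $e_\beta$ in (i) and (ii). It also gives
$$D(\alpha,\beta)=(D(\alpha,\beta)\cap\mu)\ \cup\ E\ \cup\ (D(\alpha,\delta)\setminus\theta).$$
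We compute $\ex(\xi,\alpha,\beta)$ for $\xi$ in each of these three sets.\medskip

\textbf{Case 1.} $\xi<\mu$.

Let $\beta=\beta_0>\dots>\beta_p=\varepsilon$ be the walk from $\beta$ to $\varepsilon$. Let $k\leq p$ be least with $C_{\beta_k}\cap[\xi,\varepsilon)\neq\emptyset$. The walk from $\beta$ to $\xi$ begins with $\beta_0,\dots,\beta_k$, and its next term is at most $\mu$. For $k<p$ this is because $\lambda(\varepsilon,\beta)\leq\mu$, and for $k=p$ it is because $\mu\in C_\varepsilon$. So $\ex(\xi,\alpha,\beta)=\beta_k\in\Tr(\varepsilon,\beta)$.\medskip

\textbf{Case 2.} $\xi\in E$.

Since $\xi\geq\rho_0$, Fact \ref{walk} shows that the walk from $\beta$ to $\xi$ passes through $\varepsilon$ and $\gamma$. The term after $\gamma$ is $\min(C_\gamma\setminus\xi)\leq\rho<\alpha$. So $\ex(\xi,\alpha,\beta)=\gamma$.\medskip

\textbf{Case 3.} $\xi\in D(\alpha,\delta)\setminus\theta$.

By Fact \ref{walk}, the walk from $\beta$ to $\xi$ passes through $\varepsilon$, $\gamma$ and $\delta$. So $\ex(\xi,\alpha,\beta)=\ex(\xi,\alpha,\delta)\leq\delta$.\medskip

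Since $E\neq\emptyset$, these cases give (ii) and (iii). If $\xi<\theta$, then $\ex(\xi,\alpha,\delta)=\delta$, because $\theta\in C_\delta\cap\alpha$. So only the ordinals of Case 3 contribute to $W(\alpha,\delta)$, and (i) follows.
\end{proof}

We turn to ($\bigstar$2). Fix a sparse family $\mathbf{A}$. Let $\ms{H}$ be the set of all functions $H:2^d\times2^d\ra\omega_1$ with $d<\omega$, so that $|\ms{H}|=\omega_1$. Using a partition of $\omega_1$ into $\omega_1$ stationary sets, fix $f,g:\omega_1\ra\omega$ and $\chi:\omega_1\ra\ms{H}$ such that
$$\Sigma_{m,N,H}=\{\gamma<\omega_1:f(\gamma)=m,\ g(\gamma)=N,\ \chi(\gamma)=H\}$$
is stationary for all $m,N<\omega$ and $H\in\ms{H}$.

\begin{defn}\label{pi}
Let $\alpha<\beta<\omega_1$, and let $\tau_0<\dots<\tau_{p-1}$ enumerate $W(\alpha,\beta)$. Define the \emph{candidates} $\sigma_0,\dots,\sigma_p$ by $\sigma_0=\alpha$ and
$$\sigma_{k+1}=\begin{cases}\sigma_k&\text{if }f(\sigma_k)\in A_{\tau_k,e_\beta(\tau_k)}\text{ and }f(\sigma_k)\geq g(\tau_k),\\ \tau_k&\text{otherwise.}\end{cases}$$
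Put $\pi(\alpha,\beta)=\sigma_p$.
\end{defn}

We pass from $\pi$ to a coloring by the standard device for deriving $\mathrm{Pr}_0$ from $\mathrm{Pr}_1$ (see, e.g., \cite[Section 5]{pw}). Fix distinct $r_\alpha\in2^\omega$ $(\alpha<\omega_1)$. For $\alpha<\beta$, let
$$c(\alpha,\beta)=H(r_\alpha\up d,r_\beta\up d),\quad\text{where }H=\chi(\pi(\alpha,\beta))\text{ has domain }2^d\times2^d.$$

\begin{proof}[Proof of Theorem \ref{main}]
Let $n,\ms{A},h$ be given. Shrinking $\ms{A}$, we may assume that for some $d<\omega$ and distinct $v_0,\dots,v_{n-1}\in2^d$, we have $r_{a(i)}\up d=v_i$ for all $a\in\ms{A}$ and $i<n$. Fix $H:2^d\times 2^d\ra\omega_1$ with $H(v_i,v_j)=h(i,j)$ for all $i,j<n$. It suffices to find $a,b\in\ms{A}$ and $\gamma$ such that $\max a<\min b$, $\chi(\gamma)=H$ and $\pi$ has constant value $\gamma$ on $a\times b$.

For each limit $\varepsilon<\omega_1$, choose $a_\varepsilon\in\ms{A}$ with $\varepsilon<\min a_\varepsilon$. Choose $\mu_\varepsilon\in C_\varepsilon$ such that $\lambda(\varepsilon,\beta)\leq\mu_\varepsilon$ and $D(\varepsilon,\beta)\subseteq\mu_\varepsilon$ for all $\beta\in a_\varepsilon$. Since $a_\varepsilon$ is admissible, there is $m_\varepsilon<\omega$ such that
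\begin{equation}\label{top}
m_\varepsilon\in A_{\tau,e_\beta(\tau)}\text{ and }m_\varepsilon\geq g(\tau)\quad\text{for all }\beta\in a_\varepsilon\text{ and }\tau\in\Tr(\varepsilon,\beta)\setminus\{\beta\}.
\end{equation}
By the pressing down lemma, $(\mu_\varepsilon,m_\varepsilon)$ has a constant value $(\mu,m)$ on a stationary set $\Gamma$. Then $\langle a_\varepsilon:\varepsilon\in\Gamma\rangle$ is based at $\mu$.

Take a countable $M\prec H(\omega_2)$ containing $C,e,f,g,\chi,H,\mu$ and $\langle a_\varepsilon:\varepsilon\in\Gamma\rangle$. Put $\delta=M\cap\omega_1$ and $U=U_\Gamma\cap M$. For $t\in U$, the set
$$Z_t=\{\zeta\in\Gamma\cap\delta:t\subseteq e_\zeta\}$$
is nonempty by elementarity. For $\zeta\in\Gamma\cap\delta$ we have $a_\zeta\subseteq\delta$, and we put
$$u(\zeta)=\{f(\pi(\alpha,\delta)):\alpha\in a_\zeta\}\in[\omega]^{\leq n}.$$

\textbf{Claim.} There are $t_0\in U$ and a finite $R\subseteq\omega$ such that for every $t\in U$ extending $t_0$ and every $k<\omega$, some $\zeta\in Z_t$ satisfies $u(\zeta)\cap k\subseteq R$.\smallskip

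To prove the claim, call a pair $(s,R)\in U\times[\omega]^{<\omega}$ \emph{good} if for every $t\in U$ extending $s$ there is $\zeta\in Z_t$ with $R\subseteq u(\zeta)$. The pair $(\emptyset,\emptyset)$ is good, and $|R|\leq n$ for every good pair. Let $(t_0,R)$ be good with $|R|$ as large as possible.

Let $t\supseteq t_0$ and $k$ be given. For $x\in k\setminus R$, no pair $(s,R\cup\{x\})$ is good. So every $s\in U$ has an extension $s'\in U$ such that $R\cup\{x\}\not\subseteq u(\zeta)$ for all $\zeta\in Z_{s'}$. This property passes to further extensions of $s'$. Extending $t$ once for each $x\in k\setminus R$, we reach $t^*\in U$ that has the property for all these $x$. Since $(t_0,R)$ is good, there is $\zeta\in Z_{t^*}\subseteq Z_t$ with $R\subseteq u(\zeta)$. Then $u(\zeta)\cap k\subseteq R$, and the claim is proved.\medskip

For $t\in U$ extending $t_0$ and $k<\omega$, let $\zeta_{t,k}\in Z_t$ be given by the claim. Then $u(\zeta_{t,k})\setminus R\in[\omega\setminus k]^{\leq n}$. Since $U$ is countable and $\mathbf{A}$ is sparse, there is $\gamma_0<\omega_1$ such that for all $\gamma>\gamma_0$, all $l<\omega$ and all $t\in U$ extending $t_0$,
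\begin{equation}\label{miss}
u(\zeta_{t,k})\cap A_{\gamma,l}\subseteq R\quad\text{for some }k<\omega.
\end{equation}

Fix $N<\omega$ larger than $f(\delta)$ and all elements of $R$. Apply Lemma \ref{insert} to $t_0$ and $\Sigma_{m,N,H}$. All the parameters are in $M$, so we may take the resulting $\rho$ and $\Sigma'$ in $M$. In particular, $\rho<\delta$. Pick $\gamma\in\Sigma'$ above $\delta$ and $\gamma_0$, and let $\varepsilon$ and $t'$ be given by the lemma for $\delta$ and $\gamma$. Then $t'\in U$ by Fact \ref{tree}(b), and $t'$ extends $t_0$. Put $l=e_\varepsilon(\gamma)$. By \eqref{miss}, there is $\zeta\in Z_{t'}$ with
\begin{equation}\label{erase}
u(\zeta)\cap A_{\gamma,l}\subseteq R.
\end{equation}

We have $\max a_\zeta<\delta<\min a_\varepsilon$ and $\chi(\gamma)=H$. Fix $\alpha\in a_\zeta$ and $\beta\in a_\varepsilon$. It remains to check that $\pi(\alpha,\beta)=\gamma$.

By Lemma \ref{insert}(i), the part of the computation of $\pi(\alpha,\beta)$ that reads ordinals below $\delta$ is exactly the computation of $\pi(\alpha,\delta)$. By (ii) and (iii), the next ordinal to be read is $\gamma$, possibly preceded by $\delta$. So the candidate $\sigma$ that arrives at $\gamma$ is either $\delta$ or $\pi(\alpha,\delta)$. In the first case, $f(\sigma)<N$. In the second, $f(\sigma)\in u(\zeta)$, so by \eqref{erase} either $f(\sigma)<N$ or $f(\sigma)\notin A_{\gamma,l}$. Since $g(\gamma)=N$ and $e_\beta(\gamma)=l$, in both cases $\gamma$ becomes the new candidate.

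By (iii), all ordinals read after $\gamma$ lie in $\Tr(\varepsilon,\beta)\setminus\{\beta\}$. Since $f(\gamma)=m=m_\varepsilon$, \eqref{top} shows that none of them replaces $\gamma$. Hence $\pi(\alpha,\beta)=\gamma$.
\end{proof}

\section{\texorpdfstring{$\mathfrak{t}=\omega_1$ implies $\PR$}{t = omega1 implies Pr0(omega1, omega1, omega)}}

\begin{lem}\label{tower}
Let $\langle T_\gamma:\gamma<\omega_1\rangle$ be a tower and put $A_{\gamma,l}=T_\gamma$. Then $\mathbf{A}$ is sparse and every finite subset of $\omega_1$ is $\mathbf{A}$-admissible.
\end{lem}
\begin{proof}
Finitely many members of a tower have infinite intersection, which gives admissibility.

For sparseness, let $u_k\in[\omega\setminus k]^{\leq n}$ for $k<\omega$. We may assume that no $u_k$ is empty. Write $u_k=\{x^i_k:i<n\}$, allowing repetitions. We choose infinite sets $\omega=I_0\supseteq\dots\supseteq I_n$ and ordinals $\gamma_i$ $(i<n)$. Given $I_i$, the set $\{x^i_k:k\in I_i\}$ is infinite, so it is not almost contained in some $T_{\gamma_i}$. Let $I_{i+1}=\{k\in I_i:x^i_k\notin T_{\gamma_i}\}$.

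If $\gamma\geq\max_{i<n}\gamma_i$, then $T_\gamma\subseteq^*T_{\gamma_i}$ for all $i<n$. Since $x^i_k\geq k$, it follows that $u_k\cap T_\gamma=\emptyset$ for all large $k\in I_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Assume $\mathfrak{t}=\omega_1$, and let $c$ be given by Lemma \ref{tower} and Theorem \ref{main}. Any $\omega_1$-sequence of pairwise disjoint nonempty finite sets $a_\alpha\subseteq\omega_1$ has an uncountable subsequence on which $\alpha<\beta$ implies $\max a_\alpha<\min a_\beta$. So $c$ witnesses $\PR$.

It is known that a Suslin tree $S$ forces $\mathfrak{t}=\omega_1$ (see \cite{farah}), and we recall the reason. Apply Fact \ref{par} to the algebra generated by the cones of $S$. This gives infinite sets $T_s\subseteq\omega$ $(s\in S)$ that decrease modulo finite sets along chains and are almost disjoint for incomparable nodes. Forcing with $S$ preserves $\omega_1$ and adds no reals. So if an infinite set $x$ were almost contained in $T_s$ for all $s$ on the generic branch, that branch would be the ground model set $\{s:x\subseteq^*T_s\}$, which is impossible.

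Thus $S$ forces $\PR$, and so it forces $\neg\mc{K}_2$.
\end{proof}

An \emph{S-space} is a regular hereditarily separable space that is not Lindel\"of. Todorcevic proved that there are no S-spaces if the P-ideal dichotomy holds and $\mathfrak{p}>\omega_1$ (see \cite{st11}). We obtain the converse.

\begin{cor}\label{pid}
Each of the following statements implies the next. Under the P-ideal dichotomy they are equivalent.
\begin{enumerate}
\item $\mathfrak{t}=\omega_1$.
\item $\PR$.
\item There is an S-space.
\end{enumerate}
\end{cor}
\begin{proof}
In view of Theorem \ref{thm1} and Todorcevic's theorem, only the standard implication (2)$\Rightarrow$(3) is left. Let $c$ witness (2). Define $x_\alpha\in2^{\omega_1}$ by letting $x_\alpha(\beta)=1$ iff either $\beta=\alpha$, or $\beta>\alpha$ and $c(\alpha,\beta)=1$. The subspace $X=\{x_\alpha:\alpha<\omega_1\}$ is uncountable and locally countable, so it is not Lindel\"of.

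Suppose that $X$ is not hereditarily separable. Then there are distinct $\alpha_\xi$ and finite sets $F_\xi\ni\alpha_\xi$ $(\xi<\omega_1)$ with $x_{\alpha_\xi}\up F_\eta\neq x_{\alpha_\eta}\up F_\eta$ for all $\xi<\eta$. Passing to a subsequence, assume that the $F_\xi$ form a $\Delta$-system with root $F$, that $\alpha_\xi\notin F$, and that $x_{\alpha_\xi}\up F$ does not depend on $\xi$. Assume also that the sets $a_\xi=F_\xi\setminus F$ have the same size, that $\max a_\xi<\min a_\eta$ for $\xi<\eta$, and that $w_j=x_{\alpha_\xi}(a_\xi(j))$ does not depend on $\xi$. Applying (2) with $h(i,j)=w_j$ gives $\xi<\eta$ with $x_{\alpha_\xi}\up F_\eta=x_{\alpha_\eta}\up F_\eta$, a contradiction.
\end{proof}

\textbf{Remark.} It is classical that $\mathfrak{t}>\omega_1$ implies $2^\omega=2^{\omega_1}$. So $\PR$ and the existence of an S-space both follow from $2^\omega<2^{\omega_1}$, while $\mc{K}_2$ implies $\mathfrak{t}>\omega_1$ and $2^\omega=2^{\omega_1}$.

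\section{\texorpdfstring{$\ms{K}_2$ implies $\MA$}{K2 implies MA(omega1)}}

Suppose that $\mc{Q}$ is a poset with property (K) but without precaliber $\omega_1$. We will construct two c.c.c.\ posets whose product is not c.c.c.

Fix distinct $q_\gamma\in\mc{Q}$ $(\gamma<\omega_1)$ such that $\{q_\gamma:\gamma<\omega_1\}$ has no uncountable centered subset. Call $Y\subseteq\omega_1$ centered if $\{q_\gamma:\gamma\in Y\}$ is centered. The empty set counts as centered. The following notion is an analogue of a slalom.

\begin{defn}
A finite set $X\subseteq\omega_1\times\omega$ is \emph{narrow} if for every $l<\omega$, the set $\{\gamma:(\gamma,l)\in X\}$ is a union of $l+1$ centered sets.
\end{defn}

For $x\in\omega_1\times\omega$, let $B_x$ be the collection of narrow sets containing $x$. Subsets of narrow sets are narrow. So a nonempty finite set $X$ is narrow iff $\bigcap_{x\in X}B_x\neq\emptyset$. Applying Fact \ref{par} to the algebra of sets generated by the $B_x$, we get a family $\mathbf{A}=\langle A_{\gamma,l}:\gamma<\omega_1,\ l<\omega\rangle$ of subsets of $\omega$ such that for all finite $X\subseteq\omega_1\times\omega$,
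\begin{equation}\label{narrow}
\bigcap_{(\gamma,l)\in X}A_{\gamma,l}\text{ is infinite iff }X\text{ is narrow}.
\end{equation}

\begin{lem}\label{sparse}
$\mathbf{A}$ is sparse.
\end{lem}
\begin{proof}
Suppose that $u_k=\{x^i_k:i<n\}\subseteq\omega\setminus k$ for $k<\omega$, and that for uncountably many pairs $(\gamma,l)$ the set $A_{\gamma,l}$ meets every $u_k$. Let $\mc{U}$ be a nonprincipal ultrafilter on $\omega$. There are $i<n$, $l<\omega$ and an uncountable $Y\subseteq\omega_1$ such that
$$\{k:x^i_k\in A_{\gamma,l}\}\in\mc{U}\quad\text{for all }\gamma\in Y.$$
Since $x^i_k\geq k$, any finitely many of the sets $A_{\gamma,l}$ $(\gamma\in Y)$ have infinite intersection. By \eqref{narrow}, every finite subset of $Y$ can be partitioned into $l+1$ centered sets. Being centered is a property of finite character. So by compactness of $(l+1)^Y$, the set $Y$ can itself be partitioned into $l+1$ centered sets. One of them is uncountable, contrary to the choice of the $q_\gamma$.
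\end{proof}

\begin{lem}\label{linked}
Every singleton is $\mathbf{A}$-admissible. Every uncountable family of $\mathbf{A}$-admissible sets has an uncountable subfamily in which the union of any two members is $\mathbf{A}$-admissible.
\end{lem}
\begin{proof}
For finite $a\subseteq\omega_1$ and $l<\omega$, let
$$L_l(a)=\{\tau:\tau<\beta\text{ and }e_\beta(\tau)=l\text{ for some }\beta\in a\}.$$
Each $e_\beta$ is one-to-one, so $|L_l(a)|\leq|a|$. By \eqref{narrow}, $a$ is admissible iff $L_l(a)$ is a union of $l+1$ centered sets for every $l$. In particular, singletons are admissible.

Let $\ms{B}$ be an uncountable family of admissible sets. We may assume that they all have size $n$. For $a\in\ms{B}$ and $l<2n$, write $L_l(a)=\bigcup_{j\leq l}Y^a_{l,j}$ with each $Y^a_{l,j}$ centered. Let $p^a_{l,j}\in\mc{Q}$ be a lower bound of $\{q_\tau:\tau\in Y^a_{l,j}\}$. Apply property (K) once for each of the finitely many pairs $j\leq l<2n$. This gives an uncountable $\ms{B}'\subseteq\ms{B}$ such that $p^a_{l,j}$ and $p^b_{l,j}$ are compatible for all $a,b\in\ms{B}'$ and $j\leq l<2n$.

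Let $a,b\in\ms{B}'$. For $l<2n$, the set $L_l(a\cup b)$ is the union of the $l+1$ centered sets $Y^a_{l,j}\cup Y^b_{l,j}$. For $l\geq2n$, it has at most $l$ elements. So $a\cup b$ is admissible.
\end{proof}

By Lemma \ref{sparse}, Theorem \ref{main} provides a coloring $c$ for $\mathbf{A}$. We use Galvin's pair of posets \cite{galvin}, restricted to admissible sets. For $\eta<2$, let
$$\mc{P}_\eta=\{a\in[\omega_1]^{<\omega}:a\text{ is $\mathbf{A}$-admissible and }c(\alpha,\beta)=\eta\text{ for all }\alpha<\beta\text{ in }a\},$$
ordered by reverse inclusion.

\begin{lem}\label{product}
$\mc{P}_0$ and $\mc{P}_1$ are c.c.c., and $\mc{P}_0\times\mc{P}_1$ is not.
\end{lem}
\begin{proof}
Let $\ms{B}\subseteq\mc{P}_\eta$ be uncountable. We may assume that $\ms{B}$ is a $\Delta$-system with root $F$ whose members have the same size. By Lemma \ref{linked}, we may also assume that the union of any two members is admissible. Apply Theorem \ref{main} to $\{a\setminus F:a\in\ms{B}\}$ and the constant function with value $\eta$. We get distinct $a,b\in\ms{B}$ such that every pair with one element in $a\setminus F$ and the other in $b\setminus F$ has color $\eta$. Every other pair from $a\cup b$ lies inside $a$ or inside $b$. So $a\cup b\in\mc{P}_\eta$, and $\ms{B}$ is not an antichain.

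By Lemma \ref{linked}, $(\{\alpha\},\{\alpha\})\in\mc{P}_0\times\mc{P}_1$ for all $\alpha<\omega_1$. These conditions are pairwise incompatible, since no pair has both color $0$ and color $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first assertion follows from Lemma \ref{product}, since $\mc{Q}$ was an arbitrary poset with property (K) and without precaliber $\omega_1$.

Assume $\ms{K}_2$. The product of two posets with property (K) has property (K), so the c.c.c.\ is productive. By the first assertion and $\ms{K}_2$, every c.c.c.\ poset has precaliber $\omega_1$. By the theorem of Todorcevic and Velickovic stated at the start of the introduction, $\MA$ holds. The converse is the classical fact that under $\MA$ every c.c.c.\ poset has property (K).
\end{proof}

Peng \cite[Theorem 2]{pengfr} proved that $\MA$ holds for posets with property (K), provided that in each such poset every uncountable set has an uncountable subset any three of whose elements have a common lower bound. Combining this with Theorem \ref{thm2} gives one more consequence.

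\begin{cor}
If the c.c.c.\ is productive, then $\MA$ holds for all posets with property (K).
\end{cor}

\begin{thebibliography}{99}

\bibitem{farah} I. Farah, \emph{OCA and towers in $\mathcal{P}(\mathbb{N})/\mathrm{fin}$}, Comment. Math. Univ. Carolin. 37 (1996), 861--866.

\bibitem{galvin} F. Galvin, \emph{Chain conditions and products}, Fund. Math. 108 (1980), 33--48.

\bibitem{lt} P. Larson and S. Todorcevic, \emph{Kat\v{e}tov's problem}, Trans. Amer. Math. Soc. 354 (2002), 1783--1791.

\bibitem{moore} J. T. Moore, \emph{A solution to the L space problem}, J. Amer. Math. Soc. 19 (2006), 717--736.

\bibitem{par} I. I. Parovi\v{c}enko, \emph{On a universal bicompactum of weight $\aleph$}, Dokl. Akad. Nauk SSSR 150 (1963), 36--39.

\bibitem{pengfr} Y. Peng, \emph{Fragments of Martin's axiom}, arXiv:2510.21496.

\bibitem{pengch} Y. Peng, \emph{A ccc indestructible construction with CH}, arXiv:2512.24821.

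\bibitem{pw18} Y. Peng and L. Wu, \emph{A Lindel\"of group with non-Lindel\"of square}, Adv. Math. 325 (2018), 215--242.

\bibitem{pw} Y. Peng and L. Wu, \emph{$\mathrm{MA}_{\omega_1}(S)[S]$ does not imply $\mathcal{K}_2$}, arXiv:2208.14896.

\bibitem{roth} F. Rothberger, \emph{On some problems of Hausdorff and of Sierpi\'nski}, Fund. Math. 35 (1948), 29--46.

\bibitem{st87} S. Todorcevic, \emph{Partitioning pairs of countable ordinals}, Acta Math. 159 (1987), 261--294.

\bibitem{st89} S. Todorcevic, \emph{Partition problems in topology}, Contemp. Math. 84, Amer. Math. Soc., 1989.

\bibitem{st07} S. Todorcevic, \emph{Walks on ordinals and their characteristics}, Progr. Math. 263, Birkh\"auser, 2007.

\bibitem{st11} S. Todorcevic, \emph{Combinatorial dichotomies in set theory}, Bull. Symbolic Logic 17 (2011), 1--72.

\bibitem{tv} S. Todorcevic and B. Velickovic, \emph{Martin's axiom and partitions}, Compositio Math. 63 (1987), 391--408.

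\end{thebibliography}

\end{document}
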